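\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Chat}{\hat{\mathbb{C}}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\hhat}{\hat h}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\title[Rigidity of the Green current]{Degenerations and Rigidity of the Green Current in Families of Rational Maps}
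\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be the Green current of a non-isotrivial algebraic family of rational maps over a complex curve. We classify all closed positive currents whose intersection with $T$ vanishes. Unless the maps are polynomials, these currents are the combinations of $T$ and of preperiodic curves. For polynomials there is one additional family, carried by the equipotentials. This extends the Baker--DeMarco theorem on points of height zero from algebraic curves to arbitrary currents.

As a consequence, points of small \emph{geometric} canonical height equidistribute in the \emph{complex} topology, with no arithmetic hypothesis, if and only if the family is not a family of polynomials. Both results follow from a Liouville theorem: outside the polynomial case, the complex Green function is determined by its leading-order growth at the degenerate parameters.
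\end{abstract}

\maketitle

\section{Introduction}

DeMarco and Faber \cite{DF1,DF2} showed that when a meromorphic family $f_t$ of rational maps degenerates, its measures of maximal entropy $\mu_t$ converge, and that the limit can be read from a dynamical system on the Berkovich line. That system records only the leading-order behavior of the family as $t \to 0$; see also \cite{Favre}. This article goes in the opposite direction. We show that in an algebraic family, the leading-order behavior at the finitely many degenerate parameters singles out $(\mu_t)$ among all families of measures that fit together into a closed positive current. Polynomials are the only exception, and for them we describe the failure completely.

Let $B$ be a smooth projective complex curve with function field $K$, and let $f \in K(z)$ have degree $d \geq 2$. We assume throughout that $f$ is \textbf{not isotrivial}; that is, $f$ is not conjugate over $\Kbar$ to an element of $\CC(z)$. Fix a finite nonempty set $\Sigma \subset B$ such that some homogeneous lift of $f$ has regular coefficients and nonvanishing resultant on $\Lambda = B \smallsetminus \Sigma$. Set
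\[
	X = \Lambda \times \Chat, \qquad F(t,z) = (t, f_t(z)), \qquad T = \lim_{n \to \infty} d^{-n} (F^n)^*\omega,
\]
where $\omega$ is the Fubini--Study form of mass~1 on the Riemann sphere $\Chat$. The slice of the \textbf{Green current} $T$ over $t$ is $\mu_t$.

A point $a \in \PP^1(\Kbar)$ is an algebraic function of $t$. Its graph is an irreducible curve $C_a \subset X$ of degree $\deg(a) = [K(a):K]$ over $\Lambda$, and the mass of $[C_a] \wedge T$ is $\deg(a)\, \hhat(a)$, where $\hhat$ is the canonical height of $f$ over the function field $K$ \cite{CS, GV}. By theorems of Baker \cite{Baker} and DeMarco \cite{DeMarco}, which generalize results of McMullen \cite{McMullen} and Dujardin--Favre \cite{DuF} on critical points, this mass vanishes only when $a$ is preperiodic. Our first theorem replaces $[C_a]$ by an arbitrary closed positive current.

To state it, we need some notation for polynomials. If $f$ is conjugate to a polynomial, we choose the coordinate so that $f \in K[z]$ (see Lemma~\ref{Lem: Exceptional}), and we say that $f$ \textbf{is a polynomial}. In that case, let $G(t,z) = \lim d^{-n}\log^+|f_t^n(z)|$ be the escape rate, and put
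\[
	T_s = T - dd^c \min(G,s) \qquad (0 \leq s \leq \infty).
\]
Then $T_0 = T$, the current $T_s$ is carried by $\{G = s\}$, and $T_\infty = [\Lambda \times \{\infty\}]$.

\begin{thmA}
Let $R$ be a closed positive $(1,1)$-current on $X$. If $f$ is not a polynomial, then $R \wedge T = 0$ if and only if
\[
	R = c\, T + \sum_i c_i\, [C_{a_i}]
\]
for some constants $c, c_i \geq 0$ and some preperiodic points $a_i \in \PP^1(\Kbar)$. If $f$ is a polynomial, the same holds with $c\,T$ replaced by $\int T_s \, d\rho(s)$, where $\rho$ is a finite positive measure on $[0,\infty)$.
\end{thmA}

\begin{remark}
The current $R$ is not assumed to be invariant, and nothing is assumed about its growth near $\Sigma$. Theorem~A may be read as a measure rigidity statement. For a family of Latt\`es maps, the currents in question come from measures on a torus that are invariant under monodromy, and the theorem reflects the known fact that such a measure is a combination of Haar measure and atoms at torsion points; compare \cite{BQ, BFLM}. For a general family there is no group action to work with.
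\end{remark}

The main application is to small points. For $t \in \Lambda$, let $\nu_{a,t}$ be the uniform probability measure on the $\deg(a)$ values of $a$ at $t$, counted with multiplicity.

\begin{thmB}
The following are equivalent:
\begin{enumerate}
\item $f$ is not a polynomial.
\item For every sequence of distinct points $a_j \in \PP^1(\Kbar)$ with $\hhat(a_j) \to 0$, the currents $[C_{a_j}]/\deg(a_j)$ converge to $T$ on $X$.
\end{enumerate}
When these hold, the maps $t \mapsto \nu_{a_j,t}$ converge to $t \mapsto \mu_t$ in $\kappa$-measure, for every compactly supported measure $\kappa$ on $\Lambda$ with continuous local potentials.
\end{thmB}

\begin{cor}
\label{Cor: Gap}
Suppose that $f$ is not a polynomial. Let $E \subset \Lambda$ be a non-polar compact set, and let $Z \subset \Chat$ be a closed set that contains none of the Julia sets $J(f_t)$ with $t \in E$. There exists $\varepsilon > 0$ such that only finitely many $a \in \PP^1(\Kbar)$ with $\hhat(a) < \varepsilon$ take all of their values over $E$ in $Z$.
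\end{cor}

\noindent
For instance, this gives a height gap for algebraic functions whose branches are all real on an interval; see \S\ref{Ex: Real}.

The earlier equidistribution theorems in this setting are of two kinds. Those of Baker--Rumely \cite{BR}, Faber \cite{Faber}, Gubler \cite{Gubler}, and Biswas--Cai \cite{BC} assume that the geometric height tends to zero, as we do, but their conclusions take place in the Berkovich spaces at the places of $K$. Conclusions in the complex topology have been obtained by descending to a finitely generated field and assuming that an arithmetic height tends to zero \cite{YZ, GSYY}. This is the hypothesis in the work of Ji and Xie on small curves \cite{JX}. It is much stronger than ours, since the points in Theorem~B may involve arbitrary complex constants. Closest in spirit to Theorem~B is the proof of the geometric Bogomolov conjecture by Cantat, Gao, Habegger, and Xie \cite{CGHX}, who pass from geometric heights on an abelian scheme to the Betti foliation and its monodromy.

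Theorems~A and~B both reduce to a statement about potentials. Fix a continuous function $\ell: \Lambda \to [1,\infty)$ that equals $\log|t|^{-1}$ in a local coordinate $t$ centered at each point of $\Sigma$. We call a function $u$ on $X$ \textbf{admissible} if $T + dd^c u \geq 0$ and $u \leq o(\ell)$ near $\Sigma$; see Definition~\ref{Def: Admissible}.

\begin{thmC}
If $f$ is not a polynomial, then every admissible function is constant. If $f$ is a polynomial, then the admissible functions are the functions $\phi(G)$, where $\phi: [0,\infty) \to \RR$ is convex, non-increasing, and $1$-Lipschitz.
\end{thmC}

Green currents of H\'enon maps and of surface automorphisms are known to have strong uniqueness properties \cite{Cantat, DS, SSV}. There one uses invertibility to write a competing current as a high pullback. This is not possible for $F$, and the polynomial case shows that the conclusion can fail. Our argument has three parts. First, we show that a bounded admissible function is a first integral of $T$, so that it cuts $T$ into closed pieces. By the Hodge index theorem, each piece again has an admissible potential. Second, an attracting cycle with nonconstant multiplier forces that potential to be locally constant on its basin. Third, we show that the resulting condition on a single map $f_t$ characterizes polynomials.

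Several of the tools are borrowed. The cutoff argument in Lemma~\ref{Lem: Cutoff} follows Gauthier and Vigny \cite{GV}. The use of the Hodge index theorem on a tower of blow-ups comes from \cite{BFJ}. Lemma~\ref{Lem: Closed} is a version of the integration by parts in Calabi's uniqueness theorem, as in \cite{Blocki}, and Koike \cite{Koike} has used the passage from two semipositive forms in one class to a foliation. We also rely on McMullen's theorem on stable algebraic families \cite{McMullen} and on a theorem of Lopes \cite{Lopes}; both are stated where they are used.

\begin{remark}
Our results are qualitative: we obtain no rate of convergence in Theorem~B. The convergence $\nu_{a_j,t} \to \mu_t$ can fail at individual parameters; see \S\ref{Ex: One fiber}.
\end{remark}

\section{Currents of height zero}
\label{Sec: Currents}

In this section we relate the currents of Theorem~A to admissible functions. We define the height of a current in \S\ref{Sec: Heights}, construct admissible potentials in \S\ref{Sec: Potentials}, and use them to produce new currents in \S\ref{Sec: New currents}.

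\begin{convention}
Unless stated otherwise, a \textbf{current} is a closed positive current of bidegree $(1,1)$; our reference is \cite[Ch.~III]{Demailly_book}. We take $dd^c = \frac{i}{\pi}\partial\bar\partial$. Write $\pi: X \to \Lambda$ for the projection, and let $\beta$ be an area form of mass~1 on $B$. We view $\omega$, $\beta$, and $\ell$ as objects on $X$, and we write $u_t = u(t,\cdot)$. For a current $R$, the push-forward $\pi_*R$ is a closed $0$-current, hence a constant $m(R) \geq 0$. It is the mass of almost every slice $R_t$.
\end{convention}

\subsection{Heights of currents}
\label{Sec: Heights}

Put $\omega_n = d^{-n}(F^n)^*\omega$. The coefficients and the resultant of our lift of $f$ are meromorphic on $B$, so $\omega_1 - \omega$ has a smooth potential on $X$ of size $O(\ell)$. Summing a geometric series gives a constant $A$ and continuous functions $\gamma_n$ on $X$ such that
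\begin{equation}
\label{Eq: Potentials}
	T = \omega_n + dd^c\gamma_n, \qquad |\gamma_n| \leq A\, d^{-n}\, \ell \qquad (n \geq 0).
\end{equation}
In particular, $T$ has continuous local potentials. We have $F^*T = d\cdot T$ and $F_*T = T$. Since $\omega_n \wedge \omega_n = 0$, we also have $T \wedge T = 0$.

\begin{define}
The \textbf{height} of a current $R$ on $X$ is $\hhat(R) = \int_X R \wedge T \in [0,\infty]$.
\end{define}

\begin{lem}
\label{Lem: Cutoff}
There is a constant $C$ such that for every current $R$ on $X$ and every $n \geq 0$,
\[
	\hhat(R) - C\, m(R)\, d^{-n} \ \leq \ \int_X R \wedge \omega_n \ \leq \ \hhat(R) + C\, m(R)\, d^{-n}.
\]
\end{lem}

\begin{proof}
Let $\chi$ be a smooth non-increasing function equal to~1 on $[0,1]$ and to~0 on $[2,\infty)$, and put $\chi_r = \chi(\ell/r)$ for large $r$. The form $dd^c\chi_r = r^{-2}\chi''(\ell/r)\, d\ell \wedge d^c\ell$ on $\Lambda$ is supported in $\{r \leq \ell \leq 2r\}$ and has total variation $O(1/r)$. By \eqref{Eq: Potentials},
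\[
	\left| \int \chi_r \, R \wedge (T - \omega_n) \right| = \left| \int \gamma_n \, dd^c \chi_r \wedge R \right| \leq C\, m(R)\, d^{-n}.
\]
Now let $r \to \infty$ and apply monotone convergence.
\end{proof}

The Weil height $h(a)$ is the degree of $C_a \to \Chat$ divided by $\deg(a)$, and $\hhat(a) = \lim d^{-n}h(f^n(a))$. So the lemma recovers the formula $\hhat([C_a]) = \deg(a)\,\hhat(a)$. Taking $n = 0$, it also shows that a current of finite height has finite mass with respect to $\omega + \beta$, and that a nonzero current of height zero has $m(R) > 0$.

\subsection{Admissible potentials}
\label{Sec: Potentials}

\begin{define}
\label{Def: Admissible}
A function $u: X \to [-\infty,\infty)$, not identically $-\infty$, is \textbf{admissible} if $u + p$ is plurisubharmonic for each local potential $p$ of $T$, and if $u - \varepsilon\ell$ is bounded above on $X$ for each $\varepsilon > 0$. We write $\EE$ for the set of admissible functions, and we put $T[u] = T + dd^c u$.
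\end{define}

If $u \in \EE$ and $c \in \RR$, then $u + c$, $\max(u,c)$, $\log(1 + e^u)$, and $d^{-1}u\circ F$ lie in $\EE$. If $u$ is also continuous, then the function $F_*u(t,z) = \sum_{f_t(y) = z} u(t,y)$ is continuous and lies in $\EE$, because $F_*T = T$.

Choose smooth projective surfaces $X_0 = B \times \Chat \leftarrow X_1 \leftarrow X_2 \leftarrow \cdots$, each obtained from the last by blowing up points over $\Sigma$, such that $(t,z) \mapsto f_t^n(z)$ extends to a morphism $X_n \to \Chat$. Then $\omega_n$ extends to a smooth form on $X_n$. Let $\theta_n \in H^{1,1}(X_n,\RR)$ be its class, and let $\Phi$ be the class of a fiber, so that
\[
	\theta_n^2 = \Phi^2 = 0, \qquad \theta_n\cdot\Phi = 1.
\]
By the Skoda--El Mir theorem, a current of finite height on $X$ extends by zero to a current on $X_0$. Its strict transform on $X_n$ is again the extension by zero. If the current gives no mass to any algebraic curve, then the class of this extension is nef \cite[\S6]{Demailly_reg}, and so it has non-negative self-intersection.

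\begin{prop}
\label{Prop: Hodge}
For each $n \geq 0$, let $R^{(n)}$ be a current on $X_n$, and suppose that $R^{(n+1)}$ pushes forward to $R^{(n)}$. Suppose that their classes satisfy
\[
	\{R^{(n)}\}\cdot\Phi = 1, \qquad \{R^{(n)}\}^2 \geq 0, \qquad \lim_{n \to \infty} \{R^{(n)}\}\cdot\theta_n = 0.
\]
Then the common restriction of these currents to $X$ is $T[u]$ for some $u \in \EE$.
\end{prop}

\begin{proof}
Let $T^{(n)}$ be the extension of $T$ by zero to $X_n$. By Lemma~\ref{Lem: Cutoff} and the preceding paragraph, these currents satisfy the same hypotheses. We claim that the class $\alpha_n = \{R^{(n)}\} - \{T^{(n)}\}$ is zero.

By the Hodge index theorem, $\|\alpha\| = (-\alpha^2)^{1/2}$ is a seminorm on $\Phi^\perp$ with kernel $\RR\Phi$. We have
\[
	\big\|\{R^{(n)}\} - \theta_n\big\|^2 \leq 2\,\{R^{(n)}\}\cdot\theta_n \longrightarrow 0,
\]
and likewise for $T^{(n)}$. Hence $\|\alpha_n\| \to 0$. On the other hand, $\alpha_{n+1}$ is the orthogonal sum of the pullback of $\alpha_n$ and an exceptional class, so $\|\alpha_n\| \leq \|\alpha_{n+1}\|$. Therefore $\alpha_n = c\,\Phi$ for all $n$, and $c$ is independent of $n$ by push-forward. As $c = \alpha_n\cdot\theta_n \to 0$, the claim follows.

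Thus $R^{(n)} - T^{(n)} = dd^c u$ on $X_n$ for some integrable function $u$. Pushing forward to $X_0$ shows that we may use the same $u$ for all $n$. We choose its upper semicontinuous representative on $X$.

It remains to bound $u$ near the fiber over a point of $\Sigma$. Fix $n$, and put $\varepsilon = Ad^{-n}$ and $v = \gamma_n - \varepsilon\ell$. Then $-2\varepsilon\ell \leq v \leq 0$, and $\omega_n + dd^c v = T$ over a punctured neighborhood of the point. So $v$ extends across the fiber of $X_n$ as an $\omega_n$-plurisubharmonic function, and $\omega_n + dd^c v \geq T^{(n)}$ there. It follows that $\omega_n + dd^c(u + v) \geq R^{(n)} \geq 0$. Hence $u + v$ is bounded above near the fiber, and so is $u - 2\varepsilon\ell$. Since $n$ is arbitrary, $u \in \EE$.
\end{proof}

Applying the proposition to extensions by zero, we obtain the following.

\begin{cor}
\label{Cor: Diffuse}
Let $R$ be a nonzero current of height zero that gives no mass to any algebraic curve. Then $R = m(R)\, T[u]$ for some $u \in \EE$.
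\end{cor}

\subsection{New currents from old}
\label{Sec: New currents}

\begin{lem}
\label{Lem: Closed}
Let $R$ be a current of height zero, and let $u \in \EE$ be locally bounded. Then $R \wedge T[u] = 0$, the product $uR$ is closed, and $t \mapsto \int u_t \, dR_t$ is almost everywhere constant on $\Lambda$.
\end{lem}

\begin{proof}
The function $\int u_t\, dR_t$ represents $\pi_*(uR)$. Since $R \wedge T = 0$, its Laplacian is the positive measure $\pi_*(R \wedge T[u])$. It is also at most $o(\ell)$, so it extends to a subharmonic function on the compact curve $B$. Hence it is constant, and $dd^c(uR) = R \wedge T[u] = 0$.

The same conclusion holds for $\max(u,c)$, for every $c \in \RR$. On an open set where $|u| < M$, we have
\[
	u^2 = 2\int_{-M}^M \max(u,c)\, dc - 2Mu - M^2,
\]
and so $dd^c(u^2R) = 0$ as well. Locally, write $u = p - q$ with $p, q$ bounded and plurisubharmonic. Choose smooth plurisubharmonic functions $p_j \downarrow p$ and $q_j \downarrow q$, and put $u_j = p_j - q_j$. By the Bedford--Taylor convergence theorem \cite[III.3.7]{Demailly_book},
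\[
	du_j \wedge d^c u_j \wedge R = \tfrac12\, dd^c(u_j^2 R) - u_j\, dd^c(u_j R) \ \longrightarrow \ \tfrac12\, dd^c(u^2R) - u\, dd^c(uR) = 0.
\]
The Cauchy--Schwarz inequality now gives $d(uR) = \lim du_j \wedge R = 0$.
\end{proof}

Taking $R = T$ shows that $T[u]$ has height zero. Applying the lemma once more, we get
\begin{equation}
\label{Eq: Orthogonal}
	T[u] \wedge T[v] = 0 \qquad \text{for all locally bounded } u, v \in \EE.
\end{equation}

\begin{cor}
\label{Cor: Pieces}
Let $R$ be a current of height zero with continuous local potentials. Let $v \in \EE$ be non-negative, and suppose that $vR \neq 0$. Then $vR = m\, T[w]$ for some $m > 0$ and some continuous $w \in \EE$.
\end{cor}

\begin{proof}
By Lemma~\ref{Lem: Closed}, $vR$ is a current. On an open set where $v \leq M$, so is $MR - vR$. It follows that $vR$ has height zero and gives no mass to curves, so Corollary~\ref{Cor: Diffuse} applies. The local potentials of $vR$ and $MR - vR$ are upper semicontinuous and have continuous sum. So they are continuous, and hence so is $w$.
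\end{proof}

\section{Two characterizations of polynomials}
\label{Sec: Sphere}

The two results of this section concern a single rational map. They are the source of the polynomial exception in our theorems.

\begin{convention}
In this section, $g$ is a complex rational map of degree $d \geq 2$, with Julia set $J$ and measure of maximal entropy $\mu$. Recall that $\mu$ is mixing, has support $J$, has continuous local potentials, and satisfies $g^*\mu = d\cdot\mu$. A function $u$ is \textbf{$\mu$-subharmonic} if $u + p$ is subharmonic for each local potential $p$ of $\mu$. A point is \textbf{exceptional} if its backward orbit is finite.
\end{convention}

\subsection{Potentials that vanish on the Julia set}

The Julia set is uniformly perfect \cite{MdR}, so every Fatou component $V$ is regular for the Dirichlet problem. For $x \in V$, let $\sigma_x$ be the harmonic measure of $V$ at $x$, and let $\Gamma_x$ be the Green function of $V$ with pole $x$, extended by zero. Then $dd^c\Gamma_x = \sigma_x - \delta_x$ and $g_*\sigma_x = \sigma_{g(x)}$.

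We will use the following theorem of Lopes \cite{Lopes} (see also \cite{MdR, OS}): \emph{if $\infty$ is a fixed point in the Fatou set of $g$ and $\mu = \sigma_\infty$, then $g$ is a polynomial.}

\begin{prop}
\label{Prop: Vanishing}
Let $u$ be a $\mu$-subharmonic function on $\Chat$ that vanishes $\mu$-almost everywhere. Then $u$ vanishes on $J$ and on each Fatou component that contains no exceptional point.
\end{prop}

\begin{proof}
The function $u^+ = \max(u,0)$ is bounded and $\mu$-subharmonic, so
\[
	\int du^+ \wedge d^c u^+ = \int u^+ \, d\mu - \int u^+\, (\mu + dd^c u^+) \leq 0.
\]
Hence $u \leq 0$. As $u$ is upper semicontinuous and vanishes on a dense subset of $J$, it vanishes on $J$. On a Fatou component $V$ it is subharmonic, so it is either zero or strictly negative there. Suppose that it is negative, and fix $x \in V$.

Choose $\varepsilon > 0$ such that $u \leq -\varepsilon$ on the compact set $\{\Gamma_x \geq 1\}$, and put $v = -\varepsilon\min(\Gamma_x, 1)$. By the maximum principle, $u \leq v$ on $\Chat$, with equality on $J$. So for a local potential $p$ of $\mu$, the continuous function $v + p$ inherits the sub-mean value inequality from $u + p$ at each point of $J$. It is clearly subharmonic off $J$. Thus $dd^c v \geq -\mu$, and restricting this inequality to $J$ gives $\mu \geq \varepsilon\sigma_x$. Pushing forward, we obtain
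\begin{equation}
\label{Eq: Domination}
	\mu \geq \varepsilon\,\sigma_{g^n(x)} \qquad (n \geq 0).
\end{equation}
By Sullivan's theorem \cite{Sullivan}, after replacing $g$ by an iterate, we may assume that $g^n(x)$ lies in a fixed Fatou component $V_0$ for all large $n$. There are three cases.

If $V_0$ is the immediate basin of an attracting fixed point $q$, then \eqref{Eq: Domination} gives $\mu \geq \varepsilon\sigma_q$. Since $\sigma_q$ is invariant and $\mu$ is ergodic, $\mu = \sigma_q$. By Lopes's theorem, $q$ is exceptional and $V_0$ is completely invariant. So $V = V_0$ contains an exceptional point.

If $V_0$ is a parabolic basin, then $\sigma_{g^n(x)}$ converges to a point mass at the parabolic point. This contradicts \eqref{Eq: Domination}, as $\mu$ has no atoms.

Finally, suppose that $V_0$ is a rotation domain. Averaging along the orbit of $x$ yields an invariant probability measure $\kappa$ with compact support in $V_0$ such that $\mu \geq \varepsilon\int\sigma_y\, d\kappa(y)$. By ergodicity, $\mu = \int\sigma_y\, d\kappa(y)$. Put $w = \int\Gamma_y\, d\kappa(y)$, so that $dd^c w = \mu - \kappa$. The function $d^{-1}w\circ g - w$ is then harmonic near $J$. It vanishes outside $g^{-1}(V_0)$, and it is positive on a component $V_1 \neq V_0$ of $g^{-1}(V_0)$. A small disk about a point of $\partial V_1$ meets $g^{-n}(V_1)$ for some $n \geq 1$, and this open set is disjoint from $g^{-1}(V_0)$. So our harmonic function vanishes on the whole disk, which is a contradiction.
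\end{proof}

\subsection{Potentials that are constant on a basin}

Let $U$ be a nonempty completely invariant open subset of the Fatou set. Note that $J \subset \overline{U}$. A \textbf{flat potential} on an open set $O \subset \Chat$ is a continuous function $\psi: O \to \RR$ that satisfies $dd^c\psi = \mu$ on $O$ and is locally constant on $O \cap U$. For example, the escape rate of a polynomial is a flat potential when $U$ is a bounded basin.

\begin{prop}
\label{Prop: Flat}
If there is a flat potential on some open set that meets $J$, then $g$ has an exceptional point.
\end{prop}

\begin{proof}
Let $\psi$ be a flat potential on $O$, where $O \cap J \neq \varnothing$.

\step{1} We spread $\partial\psi$ over a neighborhood of $J$. Given $x \in J$, choose $y \in O$ and $n \geq 0$ with $g^n(y) = x$, and let $e$ be the local degree of $g^n$ at $y$. Summing $\psi$ over the $e$ preimages near $y$ and multiplying by $d^n/e$ gives a flat potential near $x$. Two flat potentials on a disk about $x$ differ by a harmonic function that is locally constant on a nonempty open set, hence by a constant. So the forms $\partial\psi$, for the various flat potentials, glue to a $(1,0)$-form $\eta$ on a neighborhood $N$ of $J$. It is holomorphic on $N \smallsetminus J$, and its exterior derivative is $i\pi\mu$. If $\psi$ is flat, then so is $d^{-1}\psi\circ g$. Hence $g^*\eta = d\cdot\eta$ near $J$.

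\step{2} We define an invariant functional. Let $\chi$ be a smooth function with compact support in $N$ that equals~1 near $J$. For $\varphi$ holomorphic on the Fatou set, put
\[
	L(\varphi) = \int \varphi \; d\chi \wedge \eta.
\]
By Stokes's theorem, $L$ is independent of $\chi$, and $L(1) \neq 0$. There is a compact subset $E$ of the Fatou set such that
\begin{equation}
\label{Eq: Bounded functional}
	|L(\varphi)| \leq C \sup_E |\varphi|.
\end{equation}
Take the support of $\chi$ close to $J$, and compute $L$ with the cutoff $\chi\circ g$. Writing $g_*\varphi(z) = \sum_{g(y) = z}\varphi(y)$, a change of variables gives
\begin{equation}
\label{Eq: Invariant functional}
	L(\varphi) = d^{-1}L(g_*\varphi), \qquad \text{and hence} \qquad L(\varphi\circ g) = L(\varphi).
\end{equation}

\step{3} We find a completely invariant component. For a Fatou component $V$ with indicator function $1_V$, put $c_V = L(1_V)$. The set of components with $c_V \neq 0$ is finite by \eqref{Eq: Bounded functional}, and it is nonempty because $L(1) \neq 0$. By \eqref{Eq: Invariant functional}, $c_V = d^{-1}\deg(g|_V)\, c_{g(V)}$, so this set is completely invariant. Replacing $g$ by an iterate, we obtain a completely invariant component $V$ with $c_V \neq 0$. It cannot be a rotation domain, so $g^n$ converges locally uniformly on $V$ to a fixed point $q \in \overline{V}$. Let $\varphi$ be holomorphic on $V$ and continuous at $q$, and extend it by zero to the other components. Then
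\begin{equation}
\label{Eq: Evaluation}
	L(\varphi) = \lim_{n \to \infty} L(\varphi\circ g^n) = c_V\, \varphi(q).
\end{equation}

\step{4} We show that $q$ is exceptional. We may assume $q \neq \infty$. Suppose that $q \in J$. Apply \eqref{Eq: Evaluation} to $\varphi(z) = 1/(z - x)$ with $x \in J \smallsetminus \{q\}$, and let $x \to q$. The right side is unbounded, while the left side stays bounded by \eqref{Eq: Bounded functional}. So $q \in V$. Now \eqref{Eq: Invariant functional} and \eqref{Eq: Evaluation} give
\[
	\varphi(q) = \frac1d \sum_{g(y) = q} \varphi(y)
\]
for every holomorphic function $\varphi$ on $V$. Such functions take arbitrary values on a finite set, so $g^{-1}(q) = \{q\}$.
\end{proof}

\section{The Liouville theorem}
\label{Sec: Liouville}

We now return to the family $f$ and prove Theorem~C. In \S\ref{Sec: Multipliers} and \S\ref{Sec: Infinity} we treat admissible functions that are pluriharmonic on an attracting basin. The general case is reduced to these in \S\ref{Sec: Proof of C}.

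\begin{lem}
\label{Lem: Exceptional}
Either $f_t$ has no exceptional point for all but finitely many $t \in \Lambda$, or $f$ is conjugate over $K$ to a polynomial. In the second case, $f_t$ has exactly one exceptional point for all but finitely many $t$.
\end{lem}

\begin{proof}
The exceptional points of $f_t$ are the totally ramified fixed points of $f_t^2$. So for all but finitely many $t$, their number equals the number of exceptional points of $f$ in $\PP^1(\Kbar)$. This number is not~2, since $z^{\pm d}$ is isotrivial. If it is~1, then the exceptional point is $K$-rational, and we may move it to $\infty$.
\end{proof}

\subsection{Cycles with nonconstant multiplier}
\label{Sec: Multipliers}

We use McMullen's theorem \cite[Thm.~2.2]{McMullen} in the following form: \emph{if all multipliers of a non-isotrivial algebraic family are constant, then it is a family of flexible Latt\`es maps.} A nonconstant algebraic function takes all but finitely many values. So if $f$ is not a flexible Latt\`es family, then some iterate of $f$ has a holomorphic fixed point $q(t)$ over a disk $W \subset \Lambda$ whose multiplier satisfies
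\begin{equation}
\label{Eq: Multiplier}
	0 < |\lambda(t)| < 1, \qquad \lambda'(t) \neq 0 \qquad (t \in W).
\end{equation}
Passing to an iterate changes neither $T$ nor $\EE$, so we assume that $q(t)$ is fixed by $f_t$. Let $U_t$ be its full basin of attraction. The set $\UU = \{(t,z) : t \in W,\ z \in U_t\}$ is open, and $T = 0$ on $\UU$ because the iterates of $F$ converge there.

\begin{prop}
\label{Prop: Multiplier}
If $w \in \EE$ is continuous on $X$ and pluriharmonic on $\UU$, then $w_t$ is locally constant on $U_t$ for every $t \in W$.
\end{prop}

\begin{proof}
Suppose that $w_{t_0}$ is nonconstant on a component $V$ of $U_{t_0}$. Choose $n$ such that $V_0 = f_{t_0}^n(V)$ contains $q(t_0)$, and put $v = (F^n)_*\log(1 + e^w)$. Applying \eqref{Eq: Orthogonal} to $v$ and $d^{-1}v\circ F$ gives
\begin{equation}
\label{Eq: Two wedges}
	T[v] \wedge T[v] = 0, \qquad T[v] \wedge F^*T[v] = 0.
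\end{equation}
Near a point of $\UU$ that is not a critical value of $F^n$, let $w_k$ denote the compositions of $w$ with the local inverse branches of $F^n$. There $T[v]$ is the smooth form
\[
	\sum_k b_k \; i\,\partial w_k \wedge \bar\partial w_k, \qquad b_k > 0.
\]
By the first equation in \eqref{Eq: Two wedges}, it has rank at most~1. So all of the nonzero forms $\partial w_k$ have the same kernel, which is the kernel of $T[v]$.

Along $\{t_0\} \times V$, the kernel of $\partial w$ is spanned by $\partial_t - (\partial_t w/\partial_z w)\,\partial_z$. Its slope is meromorphic on $V$, and so is the slope of its image under the derivative of $F^n$. Since $V \to V_0$ is a finite branched covering, it follows that along $\{t_0\} \times V_0$, outside a discrete set, the kernel of $T[v]$ is a non-vertical line whose slope is meromorphic on all of $V_0$. By the second equation in \eqref{Eq: Two wedges}, this field of lines is invariant under the derivative of $F$.

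Choose Koenigs coordinates $(t,\zeta)$ near $(t_0, q(t_0))$, so that $F(t,\zeta) = (t,\lambda(t)\zeta)$. Our line is spanned by $\partial_t + \xi(\zeta)\,\partial_\zeta$, with $\xi$ meromorphic near~0. Invariance means that
\[
	\xi\big(\lambda(t_0)\zeta\big) = \lambda(t_0)\,\xi(\zeta) + \lambda'(t_0)\,\zeta.
\]
Comparing the coefficients of $\zeta$ in the Laurent expansions gives $\lambda'(t_0) = 0$, contrary to \eqref{Eq: Multiplier}.
\end{proof}

\subsection{The basin of infinity}
\label{Sec: Infinity}

In this subsection, $f$ is a polynomial. The escape rate $G$ is continuous and plurisubharmonic on $\Lambda \times \CC$, where it is a potential for $T$, and it is pluriharmonic on $\{0 < G < \infty\}$. We set $G = \infty$ on $\Lambda \times \{\infty\}$.

If $\phi$ is as in Theorem~C, then $\phi(G) \in \EE$. Indeed, $s + \phi(s)$ is convex and non-decreasing, so $G + \phi(G)$ is plurisubharmonic on $\Lambda \times \CC$; and $\phi(G)$ is bounded above, so it extends across $\Lambda \times \{\infty\}$. Define a probability measure $\rho$ on $[0,\infty]$ by $\rho((s,\infty]) = -\phi'(s+)$. Then $\phi(r) = \phi(0) - \int\min(r,s)\, d\rho(s)$, and so
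\begin{equation}
\label{Eq: Mixture}
	T[\phi(G)] = \int_{[0,\infty]} T_s \; d\rho(s).
\end{equation}
For finite $s$, the current $T_s$ has continuous potentials, and it has height zero by Lemma~\ref{Lem: Closed}.

\begin{prop}
\label{Prop: Infinity}
Let $0 \leq s < \infty$. If $w \in \EE$ is continuous on $X$ and pluriharmonic on $\{G > s\}$, then $w$ is constant on $\{G > s\}$.
\end{prop}

\begin{proof}
Applying \eqref{Eq: Orthogonal} to $\log(1 + e^w)$ and $e^{-G}$ shows that $\partial w \wedge \partial G = 0$ on $\{s < G < \infty\}$. Near a point of $\Lambda \times \{\infty\}$, let $\zeta$ be the reciprocal of a B\"ottcher coordinate. Then $(t,\zeta)$ are local coordinates and $G = -\log|\zeta|$. Hence $w = \operatorname{Re} H(\zeta)$ there, for some function $H$ holomorphic on a disk $\{|\zeta| < e^{-s_0}\}$ with $s_0 > s$.

By the maximum principle, the sets $\{G > s\}$ and $Y = \{s_0 < G < \infty\}$ have connected fibers, so they are connected. The function $\zeta$ continues analytically along every path in $Y$, with $|\zeta| = e^{-G}$, and the identity $w = \operatorname{Re} H(\zeta)$ persists. Let $r > s_0$ be a regular value of some $G_t$, and let $P$ be a component of $\{G_t < r\}$. Continuation around $\partial P$ multiplies $\zeta$ by $e^{\pm 2\pi i\mu_t(P)}$, so $\operatorname{Re} H$ is invariant under this rotation. It therefore suffices to show that the positive numbers $\mu_t(P)$ can be arbitrarily small, for then $H$ is constant.

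Let $M(t)$ be the largest value of $G_t$ at a critical point of $f_t$ in $\CC$. The sublevel sets of $M$ are compact in the moduli space of polynomials \cite{BH}, which is an affine variety. As $f$ is not isotrivial, $M$ is unbounded on $\Lambda$.

Write $k(r)$ for the number of components of $\{G_t < r\}$. These are simply connected, and $f_t$ maps them properly onto the components of $\{G_t < dr\}$. So $k(r) \geq k(dr)$. If equality holds, then each component maps with degree $d$ and contains $d-1$ critical points, which forces $M(t) < r$. Given $N \geq 1$, choose $t$ with $M(t) \geq 2d^Ns_0$, and choose a regular value $r \in (s_0, 2s_0)$. Then $k(r) > N$, and so some component has $0 < \mu_t(P) < 1/N$.
\end{proof}

\subsection{The proof of Theorem~C}
\label{Sec: Proof of C}

Let $u \in \EE$. It is the decreasing limit of the admissible functions $\max(u,-M)$, and the conclusions of the theorem pass to such limits. So we may assume that $u \geq 1$ after adding a constant. In particular, $u$ is locally bounded.

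\step{1} Suppose that $f$ is neither a polynomial nor a flexible Latt\`es family. We use the notation of \S\ref{Sec: Multipliers}. By Lemma~\ref{Lem: Closed}, for each rational $c$ the integral $\int (u_t - c)^+ \, d\mu_t$ is almost everywhere independent of $t$. These integrals determine the distribution of $u_t$ with respect to $\mu_t$, so this distribution is the same for almost every $t$. We claim that it is a point mass.

If not, choose $c$ such that $\{u_t < c\}$ and $\{u_t > c\}$ both have positive $\mu_t$-measure for almost every $t$. By Corollary~\ref{Cor: Pieces},
\[
	(u - c)^+\, T = m\, T[w]
\]
with $m > 0$ and $w \in \EE$ continuous. Both $T$ and $T[w]$ vanish on $\UU$, so $w$ is pluriharmonic there. By Proposition~\ref{Prop: Multiplier}, $w_t$ is locally constant on $U_t$ for $t \in W$. Moreover, $dd^c w = -T$ on the open set $\{u < c\}$. So for almost every $t \in W$, the function $-w_t$ is a flat potential on an open set that meets $J(f_t)$. By Proposition~\ref{Prop: Flat}, each such $f_t$ has an exceptional point. This contradicts Lemma~\ref{Lem: Exceptional} and proves the claim.

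Thus there is a constant $c$ such that, for almost every $t$, we have $u_t = c$ almost everywhere with respect to $\mu_t$. Proposition~\ref{Prop: Vanishing} and Lemma~\ref{Lem: Exceptional} show that $u_t \equiv c$ for almost every $t$. Hence $u \equiv c$.

\step{2} Suppose that $f$ is a flexible Latt\`es family. The Dirichlet energy
\[
	I(t) = \int_{\Chat} du_t \wedge d^c u_t = \int u_t \, d\mu_t - \int u_t \, d\big(T[u]\big)_t
\]
is almost everywhere equal to a constant $I$, by Lemma~\ref{Lem: Closed} applied with $R = T$ and with $R = T[u]$. It suffices to show that $I = 0$. For then almost every $u_t$ is constant, and its value $\int u_t\, d\mu_t$ does not depend on $t$.

Over a small disk $W \subset \Lambda$, there are a nonconstant holomorphic function $\tau$ with $\operatorname{Im}\tau > 0$ and a holomorphic family of double covers $\Theta_t: \CC/(\ZZ + \tau(t)\ZZ) \to \Chat$ with the following property. The map
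\[
	\Theta: W \times \RR^2/\ZZ^2 \to X, \qquad \Theta(t,x,y) = \big(t, \Theta_t(x + \tau(t)y)\big),
\]
semiconjugates $(t,\xi) \mapsto (t, k\xi + b)$ to $F$, where $k$ is an integer with $k^2 = d$, and $b$ is constant. Pull back the smooth form $\Theta^*\omega$ by the $n$th iterate of this affine map and divide by $d^n$. The coefficient of $dx \wedge dy$ tends weakly to its mean on each fiber, and the other coefficients tend to zero. Thus $\Theta^*T = 2\, dx \wedge dy$.

Since $uT$ is closed, it follows that $u\circ\Theta$ agrees almost everywhere with a function $\tilde u(x,y)$ that is independent of $t$. By conformal invariance of the energy, $\tilde u$ has square-integrable derivatives, and there is an absolute constant $C > 0$ such that
\[
	\int \big|\partial_y\tilde u - \tau(t)\,\partial_x\tilde u\big|^2 \, dx\, dy = C\, I\, \operatorname{Im}\tau(t)
\]
for almost every $t \in W$. The left side is a linear combination of $1$, $\operatorname{Re}\tau$, and $|\tau|^2$ with constant coefficients. As $\tau(W)$ is open, $I = 0$.

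\step{3} Suppose from now on that $f$ is a polynomial. We claim that for almost every $t$, the function $u_t$ is constant on the filled Julia set $\{G_t = 0\}$. By Corollary~\ref{Cor: Pieces}, $uT = m\,T[w]$ with $w$ continuous, and $w$ is pluriharmonic off the support of $T$. Proposition~\ref{Prop: Infinity} shows that $w$ is constant on $\{G > 0\}$. By continuity, $w_t$ takes the same value on $J(f_t)$. For almost every $t$, the measure $dd^c w_t = (u_t/m - 1)\mu_t$ is carried by $J(f_t)$, so $w_t$ is constant by the maximum principle. Hence $u_t = m$ almost everywhere with respect to $\mu_t$. The claim now follows from Proposition~\ref{Prop: Vanishing} and Lemma~\ref{Lem: Exceptional}. By truncation, it holds for every admissible function.

\step{4} Fix $0 < s < \infty$, and write $\mu_{t,s}$ for the slice of $T_s$ over $t$. We claim that there is a constant $\phi(s)$ such that, for almost every $t$, we have $u_t = \phi(s)$ almost everywhere with respect to $\mu_{t,s}$.

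Write $uT_s = m\,T[w]$ as in Corollary~\ref{Cor: Pieces}. Then $w$ is pluriharmonic off $\{G = 0\} \cup \{G = s\}$. For almost every $t$, the function $w_t$ is constant on $\{G_t \geq s\}$ by Proposition~\ref{Prop: Infinity}, and it is constant on $\{G_t = 0\}$ by Step~3. By the maximum principle, it is an affine function of $\min(G_t,s)$. So the slice of $T[w]$ is a linear combination of $\mu_t$ and $\mu_{t,s}$. As it is a probability measure carried by $\{G_t = s\}$, it equals $\mu_{t,s}$. The claim follows, with $\phi(s) = m$.

\step{5} We conclude the polynomial case. The function $\phi$ is measurable, being an average of $u$ against $\mu_{t,s}$. On $\{0 < G_t < \infty\}$, the measure $\int_0^\infty \mu_{t,s}\, ds = dG_t \wedge d^cG_t$ is equivalent to Lebesgue measure. By Fubini's theorem, $u = \phi(G)$ almost everywhere on $\{0 < G < \infty\}$.

On this set $u$ is plurisubharmonic and $G$ is pluriharmonic, so after a change on a null set, $\phi$ is convex. It is bounded because $u$ is locally bounded, so it is non-increasing and $\phi'(\infty) = 0$. The slices of $T[u]$ have mass~1, and they give mass $\int\phi'' = -\phi'(0+)$ to $\{0 < G_t < \infty\}$. Hence $\phi$ is 1-Lipschitz, and it extends to $[0,\infty)$.

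For almost every $t$, the difference $u_t - \phi(G_t)$ vanishes almost everywhere on $\{G_t > 0\}$, and it is constant on $\{G_t = 0\}$ by Step~3. It lies in the Sobolev space $W^{1,1}(\Chat)$, being locally a difference of subharmonic functions. A Sobolev function with at most two values is almost everywhere constant. Therefore $u = \phi(G)$ almost everywhere, and so everywhere. The converse was noted in \S\ref{Sec: Infinity}, and the proof of Theorem~C is complete. \qed

\section{Classification and equidistribution}
\label{Sec: Applications}

We now deduce Theorems~A and~B from Theorem~C.

\subsection{The proof of Theorem~A}

Let $R$ be a current of height zero. It extends by zero to $X_0$, where Siu's theorem gives a decomposition
\[
	R = R' + \sum_i c_i\,[C_i].
\]
Here $c_i > 0$, the $C_i$ are irreducible algebraic curves that meet $X$, and $R'$ gives no mass to any algebraic curve. Each term has height zero. A fiber of $\pi$ has height~1, so $C_i = C_{a_i}$ for a point $a_i$ with $\hhat(a_i) = 0$. Baker's theorem \cite{Baker} states that such a point is preperiodic when $f$ is not isotrivial.

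If $R' \neq 0$, then $R' = m\,T[u]$ for some $u \in \EE$, by Corollary~\ref{Cor: Diffuse}. When $f$ is not a polynomial, Theorem~C gives $R' = mT$. When $f$ is a polynomial, Theorem~C and \eqref{Eq: Mixture} give $R' = m\int T_s\, d\rho(s)$, and $\rho(\{\infty\}) = 0$ because $T_\infty$ is a curve.

Conversely, $T$, the currents $T_s$, and the preperiodic curves all have height zero. \qed

\subsection{The proof of Theorem~B}

The next proposition applies to polynomials as well.

\begin{prop}
\label{Prop: Limits}
Let $a_j \in \PP^1(\Kbar)$ be distinct points with $\hhat(a_j) \to 0$, and put $S_j = [C_{a_j}]/\deg(a_j)$. Every subsequence of $(S_j)$ has a further subsequence that converges on $X_0$, with a limit whose restriction to $X$ is $T[u]$ for some $u \in \EE$.
\end{prop}

\begin{proof}
Each curve is the graph of only finitely many points, so we may pass to a subsequence along which the curves are distinct. Let $S_j^{(n)}$ be the extension of $S_j$ by zero to $X_n$. By Lemma~\ref{Lem: Cutoff}, the currents $S_j^{(0)}$ have bounded mass. On $X_n$ there is a K\"ahler class obtained by subtracting an effective exceptional class from the pullback of a K\"ahler class on $X_0$. So the currents $S_j^{(n)}$ also have bounded mass, for each fixed $n$.

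By a diagonal argument, we may assume that $S_j^{(n)} \to R^{(n)}$ for every $n$. The limits are compatible under push-forward, and $\{R^{(n)}\}\cdot\Phi = 1$. Distinct irreducible curves have non-negative intersection, so
\[
	\{R^{(n)}\}^2 = \lim_{j \to \infty} \{S_j^{(n)}\}\cdot\{S_{j+1}^{(n)}\} \geq 0.
\]
Finally, Lemma~\ref{Lem: Cutoff} gives $\{R^{(n)}\}\cdot\theta_n = \lim_j \int_X S_j \wedge \omega_n \leq Cd^{-n}$. Now apply Proposition~\ref{Prop: Hodge}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
If $f$ is not a polynomial, then Proposition~\ref{Prop: Limits} and Theorem~C show that $S_j \to T$.

Suppose that $f$ is a polynomial, and fix $0 < s < \infty$. Let $x_j = \exp(d^j s) \in \CC$, and choose $a_j \in \Kbar$ with $f^j(a_j) = x_j$. Constants have bounded canonical height by Lemma~\ref{Lem: Cutoff}, so $\hhat(a_j) = O(d^{-j})$. On $C_{a_j}$ we have $G = d^{-j}G(t,x_j)$, which tends to $s$ locally uniformly in $t$. No point occurs infinitely often among the $a_j$, since it would be preperiodic and would have $G = s$ on its graph. So we obtain a sequence of distinct points of height tending to zero whose limit currents are carried by $\{G = s\}$. Thus (2) fails. In fact, Proposition~\ref{Prop: Limits}, Theorem~C, and \eqref{Eq: Mixture} show that $S_j \to T_s$.

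It remains to prove the assertion about slices when $f$ is not a polynomial. We may assume that $\kappa$ has compact support in a disk $W \subset \Lambda$. We may also pass to a subsequence along which $S_j^{(0)}$ converges on $X_0$. The class of $S_j^{(0)}$ is represented by $\omega + b_j\beta$ for a convergent sequence $b_j$, and the corresponding normalized potentials converge in $L^1(X_0)$. Since $\beta$ has a potential on $W$, we can write
\[
	S_j - T = dd^c\varphi_j \quad \text{on } W \times \Chat, \qquad \varphi_j \to 0 \text{ in } L^1_{\mathrm{loc}},
\]
with $\gamma_0 + \varphi_j$ an $\omega$-plurisubharmonic function. As $\gamma_0$ is continuous, Hartogs's lemma gives $\varphi_j \leq o(1)$ uniformly on compact sets.

The functions $t \mapsto \int(\gamma_0 + \varphi_j)(t,\cdot)\,\omega$ are subharmonic and converge in $L^1_{\mathrm{loc}}(W)$ to $\int\gamma_0(t,\cdot)\,\omega$. Because $\kappa$ has a continuous potential, their integrals against $\kappa$ converge too. Together with the upper bound, this gives
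\[
	\int_W \big\|\varphi_j(t,\cdot)\big\|_{L^1(\omega)} \, d\kappa(t) \longrightarrow 0.
\]
The assertion follows, since $\nu_{a_j,t} - \mu_t = dd^c\varphi_j(t,\cdot)$ for every $t \in W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor: Gap}]
If the corollary fails, there are distinct points $a_j$ with $\hhat(a_j) \to 0$ such that $\nu_{a_j,t}$ is carried by $Z$ for all $t \in E$. The non-polar set $E$ carries a probability measure $\kappa$ with continuous potentials. By Theorem~B, along a subsequence we have $\nu_{a_j,t} \to \mu_t$ for $\kappa$-almost every $t$. For such a parameter, $J(f_t) \subset Z$, which is a contradiction.
\end{proof}

\section{Examples}
\label{Sec: Examples}

We close with an application of Corollary~\ref{Cor: Gap}, two examples that mark the limits of our theorems, and a consequence of Theorem~A.

\subsection{Totally real algebraic functions}
\label{Ex: Real}

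Consider the family
\[
	f_t(z) = z - 1 + t/z, \qquad \Lambda = \CC^*,
\]
whose limit measure at $t = 0$ is computed in \cite[\S5.1]{DF2}. Its fixed points are $\infty$ and $t$, with multipliers $1$ and $1 - 1/t$. So it is neither isotrivial nor a polynomial. The point $0$ maps to the parabolic point $\infty$, so it lies in the Julia set, and its preimages are not real when $t > 1/4$. Let $E$ be a compact interval of positive length in $(1/4,\infty)$. By Corollary~\ref{Cor: Gap} and Baker's theorem, there is $\varepsilon > 0$ such that every algebraic function $a$ whose branches all take values in $\RR \cup \{\infty\}$ on $E$ is either preperiodic or satisfies $\hhat(a) \geq \varepsilon$.

There is no such bound when $E \subset (-\infty,0)$. For $t < 0$, the map $f_t$ preserves the upper and lower half-planes, so all iterated preimages of $-1$ are real. The point $-1$ has infinite orbit, since $f^n(-1)$ takes the value $-n-1$ at $t = 0$. So these preimages have positive heights tending to zero.

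\subsection{Convergence can fail in a single fiber}
\label{Ex: One fiber}

In the same family, $f_1(z) - 1 = (z-1)^2/z$, so $1$ is an exceptional point of $f_1$. It is not exceptional for $f$, and we may choose distinct points $a_j$ with $f^j(a_j) = 1$. Then $\hhat(a_j) \to 0$, but $\nu_{a_j,1} = \delta_1$ for every $j$.

\subsection{Isotrivial families}

Suppose that $f_t$ does not depend on $t$. For any probability measure $\nu$ on $\Chat$, the current $\int[\Lambda \times \{z\}]\, d\nu(z)$ has height zero, and every constant point has canonical height zero. So the conclusions of Theorems~A, B, and~C all fail.

\subsection{Invariant currents}

Suppose that $f$ is not a polynomial. Let $R$ be a current on $X$ that has finite mass in $B \times \Chat$ and satisfies $F_*R = R$. Its height is finite by Lemma~\ref{Lem: Cutoff}, and $\hhat(R) = \hhat(F_*R) = d\cdot\hhat(R)$. So $R$ has height zero, and Theorem~A applies. The atoms of an invariant measure are periodic, so $R$ is a combination of $T$ and of periodic curves. In particular, among families of non-atomic invariant probability measures for the maps $f_t$, only the measures of maximal entropy are the slices of a current on $B \times \Chat$ that is invariant under $F_*$.

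\end{document}
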